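\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\ot}{\otimes}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
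\newcommand{\MM}{\mathrm{M}}
\newcommand{\St}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Def}[1]{\textbf{#1}}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Crystalline cohomology rings with no topological model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mod $p$ motivic Steenrod algebra has the same form in characteristic $p$ as in characteristic zero, by a theorem of Bachmann and Hopkins. We show that the analogy with topology nevertheless fails for smooth projective varieties, and that cup products are enough to detect the failure. For every prime $p$, there is a projective homogeneous variety over $\F_p$ whose crystalline cohomology is torsion free but is not, as a graded ring, the cohomology of any topological space. The motivic homotopy type of this variety has no mixed Tate lift to characteristic zero.
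\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{Steenrod61}, Steenrod asked which graded rings are cohomology rings of spaces. The first restrictions on such a ring come from the power operations, and further ones come from operations of higher order. The $\ell$-adic cohomology of a variety is tied to topology by the \'etale homotopy type \cite{ArtinM69}. In characteristic $p$, the \'etale homotopy type sees only the slope zero part of crystalline cohomology, and it has taken some time to find out how much topology survives at the prime $p$.

Frankland and Spitzweck \cite{FranklandS} used a discrete valuation ring to carry the dual Steenrod algebra from characteristic zero to characteristic $p$, where they obtained it as a retract. The resulting power operations were studied by Primozic \cite{Primozic20} and by Annala and Elmanto \cite{AnnalaE}. Bachmann and Hopkins \cite{BachmannH} have now proved that the retract is the whole dual Steenrod algebra, together with the Hopkins--Morel isomorphism. This settles the conjectures of Voevodsky \cite{Voevodsky02} on the Steenrod algebra and on the slices of $\mathrm{MGL}$ which motivated \cite{FranklandS}. Thus the primary operations do pass from characteristic zero to characteristic $p$. In this paper we ask whether all the restrictions coming from topology pass as well. We show that they do not, even for homogeneous varieties.

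\subsection*{Crystalline cohomology rings}

Let $\kk$ be a perfect field of characteristic $p$, and $W(\kk)$ its ring of Witt vectors. Let $V$ be the tautological bundle on the Grassmannian $\Gr(r,N)$ of $r$-planes in $N$-space, and let $\Fr^* V$ be its Frobenius pullback. Denote by
\begin{equation}\label{eq:Variety}
X_{r,N} = \Fl(\Fr^* V) \to \Gr(r,N)
\end{equation}
the bundle of complete flags in $\Fr^*V$. This is a smooth projective rational variety, homogeneous under $\mathrm{GL}_N$. Its motive is a sum of Tate motives, and its crystalline cohomology ring is $\CH^*(X_{r,N}) \ot W(\kk)$.

The main result is as follows (see Theorem~\ref{thm:Main}).

\begin{theorem}\label{thm:MainIntro}
Let $r \geq p$, and let $N$ be sufficiently large in terms of $p$ and $r$. Then there is no topological space $Y$ with an isomorphism of graded $W(\kk)$-algebras
\[
H^*(Y; W(\kk)) \cong H^*_{\crys}(X_{r,N}/W(\kk)).
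\]
Likewise, the Chow ring of $X_{r,N}$, with its degrees doubled, is not the integral cohomology ring of any space.
\end{theorem}

The space $Y$ is arbitrary, and the isomorphism is not required to respect any operations. Serre's argument with supersingular elliptic curves rules out a \emph{functorial} topological model for crystalline cohomology. It says nothing about a single variety: the crystalline cohomology ring of an elliptic curve is the cohomology ring of a torus.

\subsection*{Lifting motivic spaces}

The method of \cite{FranklandS} applies to objects that extend over a discrete valuation ring of mixed characteristic. A variety with no lift as a scheme might still have a lift as a motivic space, for instance one built by attaching motivic cells. Our second result excludes this (see Theorem~\ref{thm:Lift}).

\begin{theorem}\label{thm:LiftIntro}
Let $r$ and $N$ be as in Theorem~\ref{thm:MainIntro}. Let $D$ be a discrete valuation ring with residue field $\kk$, whose fraction field embeds in $\C$. Then $X_{r,N}$ is not motivically equivalent to the special fiber of any motivic space over $D$ with mixed Tate motive.
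\end{theorem}

\subsection*{Sharpness}

The bound on $r$ is optimal. Moreover, the obstruction is seen neither by the Steenrod operations nor at any other prime (see Proposition~\ref{pr:Sharp}).

\begin{proposition}\label{pr:SharpIntro}
If $r < p$, then $H^*_{\crys}(X_{r,N}/W(\kk))$ is the cohomology ring of a space for every $N$. For all $r$ and $N$, the ring $\CH^*(X_{r,N})/p$ together with its Steenrod operations is the mod $p$ cohomology of a complex projective manifold, and $\CH^*(X_{r,N})[1/p]$ is the $\Z[1/p]$-cohomology ring of another one.
\end{proposition}

Two things are not achieved here. The bound on $N$ comes from a compactness argument and is not effective. Also, the argument is unstable, so it does not decide whether the suspension spectrum of $X_{r,N}$ lifts.

\subsection*{Relation to unstable Adams operations}

The varieties $X_{r,N}$ are among the varieties of unseparated flags of Haboush and Lauritzen \cite{HaboushL93}. Homogeneous spaces of this kind are known to violate Kodaira vanishing and to have no lift as schemes in many cases; see \cite{LauritzenR97}. Those arguments use coherent cohomology and do not concern the cohomology ring.

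Away from $p$, the Frobenius of the Grassmannians gives Sullivan's unstable Adams operation $\psi^p$ on $BU(r)$ \cite{Sullivan74}. Ishiguro proved that this self-map does not exist at the prime $p$ when $r \geq p$ \cite{Ishiguro87}. His theorem excludes the obvious model for $X_{r,N}$. We have to exclude every model, starting from a space that comes with no map to $BU(r)$ and whose cohomology operations are unknown. The final contradiction, an element of order $p^2$ in a group generated by elements of order $p$, follows Ishiguro's idea. For $p = r = 2$, the topological input is closely related to the theorem of Broto and Levi that the fiber of the degree $4$ map on $S^3$ is not a loop space \cite{BrotoL00}.

We borrow two further ideas from the theory of classifying spaces. One is to find a maximal torus algebraically, as Adams and Wilkerson did for unstable algebras \cite{AdamsW80} and Wilkerson did for $\lambda$-rings \cite{Wilkerson82}. The other is to let the Weyl group act on a mapping space, as in \cite{DwyerMW92}.

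\subsection*{Organization}

Section~\ref{sec:Setup} states the results from homotopy theory that we use. Section~\ref{sec:Flags} describes the cohomology ring of $X_{r,N}$ and proves Proposition~\ref{pr:SharpIntro}. In Section~\ref{sec:Limit} we let $N$ tend to infinity. Theorems~\ref{thm:MainIntro} and \ref{thm:LiftIntro} are proved in Sections~\ref{sec:NonReal} and \ref{sec:Lift}. The main technical step, Proposition~\ref{pr:Torus}, recovers a maximal torus in $K$-theory from the cup products. Its proof occupies Section~\ref{sec:Torus}.

\section{Setup and conventions}\label{sec:Setup}

\subsection{Complete and profinite spaces}

We write $H^*Y$ for $H^*(Y;\F_p)$. A graded vector space has \Def{finite type} if it is finite dimensional in each degree. Completion at $p$ is that of Bousfield and Kan. We use their fiber lemma in the following form \cite[II.5.1]{BousfieldK72}.

\begin{lemma}\label{lem:Fiber}
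Let $\Phi \to Y \to Z$ be a fiber sequence of connected spaces, where $Z$ is $p$-complete and $\pi_1 Z$ is a finite $p$-group. Then $\Phi$ is $p$-complete if and only if $Y$ is.
\end{lemma}

A space is \Def{$p$-finite} if it has finitely many components and finitely many non-zero homotopy groups, each a finite $p$-group. A \Def{$p$-profinite space} $\mathfrak{Y}$ is a pro-object in the $\infty$-category of $p$-finite spaces. Equivalently, it is a functor $\Map(\mathfrak{Y},-)$ from $p$-finite spaces to spaces that preserves finite limits. Its cohomology is given by
\[
H^i(\mathfrak{Y};\Z/p^j) = \pi_0 \Map(\mathfrak{Y}, K(\Z/p^j,i)).
\]
The next statement is the standard comparison between profinite and $p$-complete spaces; see \cite{Sullivan74} and \cite[\S\S 3.3--3.4]{Lurie11}.

\begin{theorem}\label{thm:Profinite}
Let $\mathfrak{Y}$ be a $p$-profinite space such that $H^*\mathfrak{Y}$ has finite type, $H^0 \mathfrak{Y} = \F_p$, and $H^1 \mathfrak{Y} = 0$. Then its homotopy limit $Y$ is simply connected and $p$-complete, and $H^*(\mathfrak{Y};\Z/p^j) \to H^*(Y;\Z/p^j)$ is an isomorphism for all $j$.
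\end{theorem}

\subsection{Lannes' functor}

Let $E$ be an elementary abelian $p$-group. Lannes' functor $T_E$ is the left adjoint of $H^*BE \ot -$ on unstable modules over the Steenrod algebra. It is exact, commutes with tensor products, and takes unstable algebras to unstable algebras. The natural map $Q \to T_E Q$ is an isomorphism when $Q$ is finite. A map of unstable algebras $\varphi \colon H \to H^*BE$ determines a connected component $T_{\varphi}H$ of $T_E H$. For these facts and the next theorem, see \cite[\S 2, \S\S 3.1--3.4]{Lannes92}; for part~(3), see also \cite{Henn01}.

\begin{theorem}\label{thm:Lannes}
Let $Y$ be a connected $p$-complete space with $H^*Y$ of finite type.
\begin{enumerate}
\item Taking cohomology is a bijection from $[BE,Y]$ to the set of maps of unstable algebras $H^*Y \to H^*BE$.
\item Let $f \colon BE \to Y$ be a map such that $T_{f^*}H^*Y$ has finite type and is zero in degree $1$. Then the component $\Map(BE,Y)_f$ is $p$-complete, and the natural map $T_{f^*}H^*Y \to H^*\Map(BE,Y)_f$ is an isomorphism.
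\item Let $\rho \colon E \to U(r)$ be a homomorphism, with centralizer $Z(\rho)$. Then multiplication $E \times Z(\rho) \to U(r)$ induces an isomorphism $T_{\rho^*}H^*BU(r) \cong H^*BZ(\rho)$.
\end{enumerate}
\end{theorem}

\subsection{Complex \texorpdfstring{$K$}{K}-theory}\label{sec:KTheory}

Write $K(Y) = K^0(Y;\Z_p)$ for $p$-adic complex $K$-theory, and $\psi$ for the Adams operation $\psi^p$. It is a $\Z_p$-algebra endomorphism with $\psi(a) \equiv a^p$ modulo $pK(Y)$.

Suppose that $Y$ is connected and $H^*(Y;\Z_p)$ lies in even degrees. Then the Atiyah--Hirzebruch spectral sequence collapses. So $K(Y)$ is complete and separated for the skeletal filtration, and its associated graded ring is naturally $H^*(Y;\Z_p)$. If this ring is also torsion free, then the Chern character embeds $K(Y)$ in $\prod_n H^{2n}(Y;\Z_p)[1/p]$. Under this embedding, $\psi$ multiplies the component of degree $2n$ by $p^n$, and passing to the associated graded amounts to taking leading terms.

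Let $\St^j$ denote the reduced powers, with $\St^j = \mathrm{Sq}^{2j}$ when $p=2$, and let $\chi$ be the antipode of the Steenrod algebra. The following theorem of Adams \cite[Theorems~1, 2]{Adams61} is a statement about universal classes on the connective covers of $BU$. It therefore applies to any space, and with $p$-adic coefficients.

\begin{theorem}\label{thm:Adams}
Suppose that $H^*(Y;\Z_p)$ is even and torsion free, and that $a \in K(Y)$ has filtration at least $2n$. Then $p^j \, \mathrm{ch}_{n+j(p-1)}(a)$ lies in $H^*(Y;\Z_p)$, and its reduction modulo $p$ is $\chi(\St^j)$ applied to the reduction of $\mathrm{ch}_n(a)$.
\end{theorem}

Finally, let $G$ be a finite $p$-group. By Atiyah's completion theorem \cite{Atiyah61}, $K(BG)$ is the complex representation ring of $G$ tensored with $\Z_p$. Its elements are determined by their characters, and $(\psi a)(\gamma) = a(\gamma^p)$ for $\gamma \in G$.

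\section{Flags in a Frobenius pullback}\label{sec:Flags}

\subsection{The cohomology ring}

The variety $X_{r,N}$ of \eqref{eq:Variety} is defined over $\F_p$, and we use the same notation for its base change to $\kk$. Let $c_i$ be the Chern classes of $V$, and $x_1, \ldots, x_r$ the first Chern classes of the successive quotients of the universal flag. Frobenius pullback raises line bundles to the $p$th power, so $c_i(\Fr^*V) = p^i c_i$ by the splitting principle. The projective bundle formula gives
\begin{equation}\label{eq:Chow}
\CH^*(X_{r,N}) = \CH^*(\Gr(r,N))[x_1, \ldots, x_r]/(e_i(x) - p^i c_i \mid 1 \leq i \leq r),
\end{equation}
where $e_i$ is the $i$th elementary symmetric polynomial. The same computation in crystalline cohomology \cite{BerthelotI70} shows that $H^*_{\crys}(X_{r,N}/W(\kk))$ is this ring tensored with $W(\kk)$, with its degrees doubled. From now on, we use the doubled grading.

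\begin{notation}
Let
\[
R_r = \Z_p[c_1, \ldots, c_r, x_1, \ldots, x_r]/(e_i(x) - p^i c_i \mid 1 \leq i \leq r), \qquad |c_i| = 2i, \quad |x_i| = 2.
\]
For a graded ring $R$, write $R^{\leq n}$ for its quotient by the elements of degree greater than $n$.
\end{notation}

The classes $c_i$ generate the Chow ring of the Grassmannian, with no relations in codimension at most $N-r$. Therefore
\begin{equation}\label{eq:StableRange}
H^*_{\crys}(X_{r,N}/W(\kk))^{\leq n} \cong R_r^{\leq n} \ot_{\Z_p} W(\kk) \quad \text{for } n \leq 2(N-r).
\end{equation}

\begin{proposition}\label{pr:Sharp}
\begin{enumerate}
\item If $r<p$, then $H^*_{\crys}(X_{r,N}/W(\kk)) \cong H^*(Y;W(\kk))$ for some space $Y$.
\item The ring $\CH^*(X_{r,N})/p$ is isomorphic to $H^*(\Gr(r,\C^N) \times \Fl(\C^r))$, compatibly with the reduced powers of \cite{Primozic20}.
\item The ring $\CH^*(X_{r,N})[1/p]$ is the $\Z[1/p]$-cohomology ring of the flag bundle $\Fl(V)$ over $\Gr(r,\C^N)$.
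\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\TT \subset U(r)$ be the diagonal torus. Since $p$ does not divide $r!$, the map $B(\TT \rtimes \Si_r) \to BU(r)$ is an equivalence after $p$-completion. The endomorphism $(t,w) \mapsto (t^p,w)$ of $\TT \rtimes \Si_r$ thus gives a self-map of $BU(r)^{\wedge}_p$ sending $c_i$ to $p^i c_i$. Precompose it with the classifying map of $V$ on $\Gr(r,\C^N)$, and let $Y$ be the pullback of the fibration $B\TT^{\wedge}_p \to BU(r)^{\wedge}_p$ along the composite. By the Leray--Hirsch theorem, its cohomology with coefficients in $W(\kk)/p^j$ is given by the formula~\eqref{eq:Chow}. Now take the limit over $j$.

(2) Modulo $p$, the relations in \eqref{eq:Chow} become $e_i(x)=0$, which gives the ring isomorphism. On both sides, the total reduced power is natural, is multiplicative, and sends a first Chern class $x$ to $x + x^p$. By the splitting principle, it acts on the generators $c_i$ and $x_i$ by the same formulas.

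(3) Send $x_i$ to $p$ times the $i$th Chern root of $V$.
\end{proof}

\subsection{Forms}

Since we allow isomorphisms over $W(\kk)$, we need to consider twisted forms of $R_r$.

\begin{definition}
A \Def{form} of $R_r$ is a graded $\Z_p$-algebra $R$, free of finite rank in each degree, such that $R \ot_{\Z_p} W(\Omega) \cong R_r \ot_{\Z_p} W(\Omega)$ for some algebraically closed field $\Omega$ of characteristic $p$.
\end{definition}

\begin{notation}\label{nota:Form}
Let $R$ be a form of $R_r$. Define a lattice $M \subset R^2[1/p]$ by requiring that $pM$ be the set of elements of $R^2$ that are nilpotent modulo $p$. Let $Q \subset R/p$ be the subalgebra generated by the image of $pM$, and $Q^+$ its ideal of elements of positive degree.
\end{notation}

\begin{lemma}\label{lem:Form}
Let $R$ be a form of $R_r$.
\begin{enumerate}
\item The $\Z_p$-algebra $R$ is finitely generated, and $R[1/p] = \Sym(M)[1/p]$. The ring $\Sym(M)$ contains $R$ and is finite over it. In particular, it is the normalization of $R$.
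\item The algebra $Q$ is finite dimensional, and $R/p$ is a free $Q$-module.
\item The kernel of $R/p \to \Sym(M/p)$ is generated by $Q^+$. After extending scalars to $\Omega$, the image is the ring of symmetric polynomials in some basis of $M \ot \Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $R = R_r$. This ring is free over $\Z_p[c_1, \ldots, c_r]$, hence torsion free. The map
\[
R_r \to \Z_p[y_1, \ldots, y_r], \qquad x_i \mapsto p y_i, \quad c_i \mapsto e_i(y),
\]
is finite. It is an isomorphism after inverting $p$, so it is injective. Modulo $p$, we have
\[
R_r/p = \F_p[c_1, \ldots, c_r] \ot \F_p[x_1, \ldots, x_r]/(e_1(x), \ldots, e_r(x)),
\]
and the second factor has dimension $r!$. Since $pc_1 = \sum x_i$, it follows that $pM$ is spanned by the $x_i$. Thus $M$ is spanned by the $y_i$, and $Q$ is the second factor. This proves all three statements for $R_r$.

The formation of $M$ and $Q$ commutes with the extension $\Z_p \to W(\Omega)$, because a reduced $\F_p$-algebra stays reduced over $\Omega$. The general case follows by faithfully flat descent.
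\end{proof}

\section{Passage to the limit}\label{sec:Limit}

Lannes' theory gives no information about a finite complex, so we first pass to an infinite one. The next lemma is a version of Sullivan's compactness argument.

\begin{lemma}\label{lem:Limit}
Suppose that for every $n \geq 1$ there are a perfect field $\kk_n$ of characteristic $p$, a space $Y_n$, and an isomorphism of graded $W(\kk_n)$-algebras
\begin{equation}\label{eq:Approx}
H^*(Y_n; W(\kk_n)/p^n)^{\leq n} \cong R_r^{\leq n} \ot W(\kk_n)/p^n.
\end{equation}
Then there is a simply connected $p$-complete space $Y$ such that $H^*(Y;\Z_p)$ is a form of $R_r$.
\end{lemma}

\begin{proof}
The $\Z/p^n$-module $W(\kk_n)/p^n$ is free, hence injective. So the left side of \eqref{eq:Approx} is the module of homomorphisms from $H_*(Y_n;\Z/p^n)$ to it. Every $\Z/p^n$-module is a sum of cyclic ones, and it follows that $H_i(Y_n;\Z/p^n)$ is free of the same finite rank as $R_r^i$ for $i \leq n$. By universal coefficients, for $i,j \leq n$ we have
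\[
H^i(Y_n;\Z/p^j) = H^i(Y_n;\Z/p^n)/p^j, \qquad H^i(Y_n;\Z/p^j) \ot W(\kk_n) \cong R_r^i \ot W(\kk_n)/p^j.
\]
These isomorphisms are compatible with products and with change of $j$.

Choose a non-principal ultrafilter $\mathcal{U}$ on the positive integers. The functor on $p$-finite spaces
\[
Z \mapsto \operatorname*{colim}_{S \in \mathcal{U}} \, \prod_{n \in S} \Map(Y_n,Z)
\]
preserves finite limits, since the colimit is filtered. It defines a $p$-profinite space $\mathfrak{Y}$ for which $H^i(\mathfrak{Y};\Z/p^j)$ is the ultraproduct of the groups $H^i(Y_n;\Z/p^j)$. This is a free $\Z/p^j$-module of the same rank as $R_r^i$. So Theorem~\ref{thm:Profinite} applies. Let $Y$ be the homotopy limit of $\mathfrak{Y}$. Then $R = H^*(Y;\Z_p)$ is free of finite rank in each degree, and $R/p^j = H^*(\mathfrak{Y};\Z/p^j)$.

Let $\Omega$ be the ultraproduct of algebraic closures $\overline{\kk}_n$. Then $W(\Omega)/p^j$ is the ultraproduct of the rings $W(\overline{\kk}_n)/p^j$. The isomorphisms above yield compatible isomorphisms of graded algebras $R \ot W(\Omega)/p^j \cong R_r \ot W(\Omega)/p^j$. Taking the limit over $j$ in each degree shows that $R$ is a form of $R_r$.
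\end{proof}

\section{Non-realizability}\label{sec:NonReal}

This section proves Theorem~\ref{thm:MainIntro}. Until the end of Lemma~\ref{lem:Wreath}, $Y$ denotes a simply connected $p$-complete space such that $R = H^*(Y;\Z_p)$ is a form of $R_r$. We keep Notation~\ref{nota:Form}. The subalgebra $Q \subset H^*Y = R/p$ is closed under the Steenrod operations, since it is generated in degree $2$ and $H^*Y$ is even.

\subsection{Operations on the cohomology of \texorpdfstring{$Y$}{Y}}

\begin{notation}\label{nota:Lambda}
Let $\widehat{S} = \prod_n R^{2n}[1/p]$. By Lemma~\ref{lem:Form}, this is the ring of power series over $\Q_p$ on a basis of $M$. View $\La = K(Y)$ as a subring of $\widehat{S}$ by the Chern character. For a lattice $L \subset M[1/p]$ with basis $\xi_1, \ldots, \xi_r$, let
\[
A_L = \Z_p[[e^{\xi_1}-1, \ldots, e^{\xi_r}-1]] \subset \widehat{S}.
\]
This is the $K$-theory of the Eilenberg--MacLane space $K(L^{\vee},2)$. Its associated graded ring is $\Sym(L)$, and $\psi(A_L) = A_{pL}$. The inclusion $pM \subset H^2(Y;\Z_p)$ classifies a map
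\[
x \colon Y \to K((pM)^{\vee},2),
\]
which induces an inclusion $A_{pM} \subset \La$.
\end{notation}

The following statement will be proved in Section~\ref{sec:Torus}.

\begin{proposition}\label{pr:Torus}
We have $\La \subset A_M$. Consequently, $\psi(\La) \subset A_{pM}$.
\end{proposition}

\begin{corollary}\label{cor:Steenrod}
There is an isomorphism of unstable algebras $H^*Y/(Q^+) \cong H^*BU(r)$.
\end{corollary}

\begin{proof}
Give $\Sym(M/p) = H^*K(M^{\vee},2)$ its usual Steenrod operations. Every homogeneous element of $R$ is the leading term of some $a \in \La$, and $a$ also lies in $A_M$. Apply Theorem~\ref{thm:Adams} to $a$ on the two spaces $Y$ and $K(M^{\vee},2)$. This shows that $H^*Y \to \Sym(M/p)$ commutes with all $\chi(\St^j)$. Both algebras are even, so it is a map of unstable algebras. By Lemma~\ref{lem:Form}, it identifies $\overline{H} = H^*Y/(Q^+)$ with an unstable subalgebra of $\Sym(M/p)$. Moreover, $\overline{H} \ot \Omega$ is the ring of invariants for a permutation action of $\Si_r$ on $M \ot \Omega$.

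We check that this action is defined over $\F_p$. Extend $\St^1$ to an $\Omega$-linear derivation of $\Sym(M \ot \Omega)$. For $w \in \Si_r$, the derivations $\St^1$ and $w \St^1 w^{-1}$ agree on the invariants. They are therefore equal, as the extension of fraction fields is finite and separable. Let $t_1, \ldots, t_r$ be a basis of $M/p$ and write $w t_i = \sum_j a_{ij} t_j$. Then
\[
\sum_j a_{ij} t_j^p = \St^1(w t_i) = w(\St^1 t_i) = \sum_j a_{ij}^p t_j^p,
\]
so that $a_{ij} \in \F_p$. Hence $\Si_r$ acts on $M/p$, and $\overline{H} = \Sym(M/p)^{\Si_r}$. By the Noether--Deuring theorem, $M/p$ is isomorphic to the standard permutation module over $\F_p$. Thus $\overline{H} \cong H^*BU(r)$.
\end{proof}

\subsection{A map from a wreath product}

\begin{notation}
Assume that $r \geq p$. Let $\TT \subset U(r)$ be the diagonal torus, with $H^*B\TT = \F_p[t_1, \ldots, t_r]$. Let $E = (\mu_p)^r \subset \TT$, and let $E_0 \subset E$ be the product of the last $r-p$ factors. Let $C$ be the group generated by the cycle $\sigma = (1\,2 \cdots p)$. It acts on $E$ by permuting the factors, and it fixes $E_0$ pointwise. Put $G = E \rtimes C$.

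By Corollary~\ref{cor:Steenrod} and Theorem~\ref{thm:Lannes}(1), there is a map $f \colon BE \to Y$ inducing the composite
\[
H^*Y \to H^*Y/(Q^+) \cong H^*BU(r) \to H^*BE.
\]
Let $Y_E$ be the component of $f$ in $\Map(BE,Y)$, and $Y_{E_0}$ the component of its restriction in $\Map(BE_0,Y)$. Evaluation at the base point makes their cohomology rings into $Q$-algebras.
\end{notation}

\begin{lemma}\label{lem:Mapping}
The spaces $Y_E$ and $Y_{E_0}$ are $p$-complete, and their cohomology rings are free over $Q$. There are isomorphisms, compatible with restriction,
\[
H^*Y_E/(Q^+) \cong H^*B\TT, \qquad H^*Y_{E_0}/(Q^+) \cong H^*B(U(p) \times U(1)^{r-p}).
\]
The group $C$ acts on $Y_E$, and it permutes the classes $t_1, \ldots, t_p$ cyclically.
\end{lemma}

\begin{proof}
Write $H = H^*Y$ and $\overline{H} = H/(Q^+)$. The ideals $Q^{\geq j}H$ form a finite filtration of $H$ by unstable modules. Since $H$ is free over $Q$, multiplication gives isomorphisms of unstable modules
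\[
(Q^{\geq j}/Q^{\geq j+1}) \ot \overline{H} \cong Q^{\geq j}H/Q^{\geq j+1}H.
\]
The functor $T_E$ is exact, commutes with tensor products, and fixes finite modules. So the same isomorphisms hold with $T_E H$ and $T_E \overline{H}$ in place of $H$ and $\overline{H}$. In other words, $T_E H$ is free over $Q$, and $T_E H/(Q^+) = T_E \overline{H}$.

The centralizer of $E$ in $U(r)$ is $\TT$. By Theorem~\ref{thm:Lannes}(3), the component $T_{f^*}H$ is free over $Q$ with quotient $H^*B\TT$. In particular, it is even and of finite type, so Theorem~\ref{thm:Lannes}(2) identifies it with $H^*Y_E$. The same argument applies to $E_0$, whose centralizer is $U(p) \times U(1)^{r-p}$.

The automorphism $\sigma$ of $E$ is conjugation by a permutation matrix. Hence $f \circ B\sigma$ and $f$ induce the same map on cohomology, and so they are homotopic. Thus $C$ preserves the component $Y_E$. The remaining assertions follow from the naturality of the isomorphisms in Theorem~\ref{thm:Lannes}.
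\end{proof}

\begin{lemma}\label{lem:Wreath}
The map $f$ extends, up to homotopy, to a map $g \colon BG \to Y$.
\end{lemma}

\begin{proof}
We will find a section of the Borel construction $(Y_E)_{hC} \to BC$.

Since $H^*Y_E$ and $H^*Y_{E_0}$ are even, all their classes lift to $\Z_p$-coefficients. Choose a map $\eta \colon Y_E \to K(\Z_p,2)$ whose class reduces to $t_1$ modulo $p$ and $Q^+$. Likewise, choose a map $\eta' \colon Y_{E_0} \to K(\Z_p,2)^{r-p}$ whose components reduce to $t_{p+1}, \ldots, t_r$. Define
\[
\theta \colon Y_E \to K(\Z_p,2)^p \times K(\Z_p,2)^{r-p}, \qquad h \mapsto \left( \eta(h), \eta(\sigma h), \ldots, \eta(\sigma^{p-1}h), \eta'(h|_{BE_0}) \right).
\]
This map is $C$-equivariant, where $C$ permutes the first $p$ factors of the target and fixes the others. Its homotopy fiber $\Phi$ over the base point is therefore a $C$-space, with an equivariant map to $Y_E$.

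The map $Q \ot H^*(K(\Z_p,2)^r) \to H^*Y_E$ induced by $\theta$ is a map of free $Q$-modules. It is an isomorphism modulo $Q^+$ by Lemma~\ref{lem:Mapping}, hence an isomorphism. The Eilenberg--Moore spectral sequence then shows that $Q \to H^*\Phi$ is an isomorphism. In particular, $\Phi$ is connected. By Lemma~\ref{lem:Fiber}, first $\Phi$ and then $\Phi_{hC}$ are $p$-complete.

Evaluation at the base point of $BE$ is $C$-invariant, so it induces a map $\Phi_{hC} \to Y$. By the Leray--Hirsch theorem, the resulting map of unstable algebras
\[
Q \ot H^*BC \to H^*\Phi_{hC}
\]
is an isomorphism. The augmentation of $Q$ now gives a retraction of unstable algebras $H^*\Phi_{hC} \to H^*BC$. By Theorem~\ref{thm:Lannes}(1), it is induced by a map $BC \to \Phi_{hC}$, whose composite with the projection to $BC$ is homotopic to the identity. Hence the fibration $\Phi_{hC} \to BC$ has a section, and so does $(Y_E)_{hC} \to BC$.

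The evaluation map $BE \times Y_E \to Y$ is $C$-invariant. Using the section, we obtain the composite
\[
g \colon BG \simeq (BE)_{hC} \to (BE)_{hC} \times_{BC} (Y_E)_{hC} = (BE \times Y_E)_{hC} \to Y.
\]
Its restriction to the fiber $BE$ is a point of $Y_E$, and so is homotopic to $f$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:MainIntro}}

\begin{theorem}\label{thm:Infinite}
Let $r \geq p$. There is no simply connected $p$-complete space $Y$ such that $H^*(Y;\Z_p)$ is a form of $R_r$.
\end{theorem}

\begin{proof}
Suppose that $Y$ exists, and let $g \colon BG \to Y$ be the map from Lemma~\ref{lem:Wreath}.

We claim that $x \circ g$ is null-homotopic. Let $\xi \in pM$, and regard $g^*\xi$ as an element of $H^2(BG;\Z_p) = \Hom(G,\Q_p/\Z_p)$. The $\Z_p$-cohomology ring of a group of order $p$ is $\Z_p[u]/(pu)$, in which no non-zero class of degree $2$ is nilpotent modulo $p$. Since $\xi$ is nilpotent modulo $p$, the character $g^*\xi$ vanishes on every subgroup of order $p$. Such subgroups generate $G$, so $g^*\xi = 0$. This proves the claim.

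It follows that $g^* \colon \La \to K(BG)$ kills the augmentation ideal of $A_{pM}$. Let $I \subset \La$ be the augmentation ideal, and let $a \in I$. By Proposition~\ref{pr:Torus}, $\psi(a)$ lies in the augmentation ideal of $A_{pM}$. Hence $\psi(g^*a) = 0$. In terms of characters, this says
\begin{equation}\label{eq:Character}
(g^*a)(\gamma^p) = 0 \quad \text{for all } \gamma \in G.
\end{equation}

Let $\zeta$ generate $\mu_p$, and take $\gamma = (\zeta,1,\ldots,1) \cdot \sigma$. Then
\[
z = \gamma^p = (\underbrace{\zeta, \ldots, \zeta}_{p}, 1, \ldots, 1) \in E.
\]
Every element of the subgroup $\langle z \rangle$ is a $p$th power in $G$. By \eqref{eq:Character}, the map $I \to K(B\langle z \rangle)$ is zero. Both $Y$ and $B\langle z \rangle$ have even $\Z_p$-cohomology. Passing to associated graded rings, we find that $H^*(Y;\Z_p) \to H^*(B\langle z \rangle;\Z_p)$ is zero in positive degrees. Since $H^*Y = R/p$, the same holds with coefficients in $\F_p$.

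On the other hand, $g$ restricts to $f$ on $BE$. So this map is the composite of the surjection $H^*Y \to H^*BU(r)$ with the restriction to $\langle z \rangle$. That restriction sends the total Chern class to $(1+u)^p = 1 + u^p \neq 1$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:Main}
Let $r \geq p$. There is an integer $n$, depending only on $p$ and $r$, with the following property. If $2(N-r) \geq n$ and $\kk$ is a perfect field of characteristic $p$, then none of the graded algebras
\[
H^*_{\crys}(X_{r,N}/W(\kk))/p^n, \qquad H^*_{\crys}(X_{r,N}/W(\kk)), \qquad \CH^*(X_{r,N})
\]
is the cohomology of a space, with coefficients in $W(\kk)/p^n$, $W(\kk)$, and $\Z$ respectively.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:Limit} and Theorem~\ref{thm:Infinite}, there is an $n$ for which no isomorphism~\eqref{eq:Approx} exists, whatever the field and the space. Together with \eqref{eq:StableRange}, this proves the statement for the first algebra. The other two are torsion free. A space realizing one of them would therefore realize its reduction modulo $p^n$, which is the first algebra (with $\kk = \F_p$ in the case of the Chow ring).
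\end{proof}

\begin{remark}
The proof uses only the cohomology in degrees at most $n$. So the conclusion for crystalline cohomology holds for every smooth proper variety whose crystalline cohomology ring agrees with $R_r \ot W(\kk)$ in degrees at most $n+1$.
\end{remark}

\section{Motivic spaces over a discrete valuation ring}\label{sec:Lift}

Let $D$ be a discrete valuation ring with residue field $\kk$ and fraction field $\KK \subset \C$, and let $i \colon \Spec(\kk) \to \Spec(D)$ be the closed point. As in \cite{FranklandS}, we use Spitzweck's motivic Eilenberg--MacLane spectrum $\MM\Z$, which is stable under base change \cite{Spitzweck18}.

\begin{definition}
The \Def{motive} of a motivic space $\mathcal{Y}$ is the $\MM\Z$-module $\MM\Z \wedge \Si^{\infty}\mathcal{Y}_+$. An $\MM\Z$-module is \Def{mixed Tate} if it lies in the thick subcategory generated by the modules $\Si^{a,b}\MM\Z$.
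\end{definition}

\begin{lemma}\label{lem:Vanishing}
Let $S$ be $\Spec(D)$ or the spectrum of a field. Then $H^{0,0}(S;\Z) = \Z$. For $(a,b) \neq (0,0)$, we have $H^{a,b}(S;\Z) = 0$ whenever $b \leq 0$ or $a \geq 2b$.
\end{lemma}

\begin{proof}
For fields this is standard. Purity for $\MM\Z$ (see \cite[Theorem~7.4]{Spitzweck18} or \cite[\S 8]{FranklandS}) gives exact sequences
\[
H^{a-2,b-1}(\kk;\Z) \to H^{a,b}(D;\Z) \to H^{a,b}(\KK;\Z) \to H^{a-1,b-1}(\kk;\Z).
\]
These settle every case except that of $H^{2,1}(D;\Z) = \mathrm{Pic}(D)$, which is zero.
\end{proof}

\begin{theorem}\label{thm:Lift}
Let $r$ and $N$ be as in Theorem~\ref{thm:Main}. There is no motivic space $\mathcal{Y}$ over $D$ with mixed Tate motive such that $i^*\mathcal{Y}$ is equivalent to $X_{r,N}$.
\end{theorem}

\begin{proof}
Suppose that $\mathcal{Y}$ exists, and let $\mathcal{M}$ be its motive. Over $D$ or over $\kk$, let $\mathcal{T}_b$ be the thick subcategory generated by $\Si^{0,b}\MM\Z$. By Lemma~\ref{lem:Vanishing}, $\mathcal{T}_b$ is equivalent to the category of perfect complexes of abelian groups, and all maps from $\mathcal{T}_b$ to $\mathcal{T}_{b'}$ vanish for $b > b'$. Hence every mixed Tate module has a functorial finite filtration with quotients in the $\mathcal{T}_b$. The functor $i^*$ preserves this filtration and is an equivalence on each $\mathcal{T}_b$.

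The motive $i^*\mathcal{M}$ of $X_{r,N}$ is a finite sum of modules $\Si^{2b,b}\MM\Z$. So each filtration quotient of $\mathcal{M}$ is such a sum. The extensions between the quotients are classified by groups $H^{2b+1,b}(D;\Z)$, which vanish. Therefore $\mathcal{M}$ is itself a finite sum of modules $\Si^{2b,b}\MM\Z$.

By Lemma~\ref{lem:Vanishing}, the restriction maps are then ring isomorphisms
\[
\CH^*(X_{r,N}) \xleftarrow{\ \cong\ } H^{2*,*}(\mathcal{Y};\Z) \xrightarrow{\ \cong\ } H^{2*,*}(\mathcal{Y}_{\C};\Z).
\]
Let $Y$ be the Betti realization of $\mathcal{Y}_{\C}$. Betti realization is symmetric monoidal, and it sends $S^{2b,b}$ to $S^{2b}$ and $\MM\Z$ to $H\Z$; see \cite[\S 5]{Levine14}. Applying it to the decomposition of $\mathcal{M}$ shows that the ring map $H^{2*,*}(\mathcal{Y}_{\C};\Z) \to H^*(Y;\Z)$ is an isomorphism. This contradicts Theorem~\ref{thm:Main}.
\end{proof}

\section{A maximal torus in \texorpdfstring{$K$}{K}-theory}\label{sec:Torus}

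It remains to prove Proposition~\ref{pr:Torus}. We keep Notation~\ref{nota:Lambda} and write $A = A_{pM}$. Let $I \subset \La$ and $J \subset A$ be the augmentation ideals, and let $\epsilon \colon \La \to \Z_p$ be the augmentation.

The ring $\La$ is complete for its filtration, and its associated graded ring $R$ is finitely generated over $\Z_p$. Lifting homogeneous generators presents $\La$ as a quotient of a power series ring over $\Z_p$, in such a way that the filtration is induced by a weighted degree. Therefore $\La$ is a complete Noetherian local ring, and its filtration is cofinal with the powers of $I$. It is a domain, being a subring of $\widehat{S}$. Let $\fm$ be its maximal ideal. Since $R[1/p] = \Sym(pM)[1/p]$, the completed localizations of $A$ at $J$ and of $\La$ at $I$ coincide:
\begin{equation}\label{eq:Completions}
\widehat{A}_J = \widehat{\La}_I = \widehat{S}.
\end{equation}

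For $a \in \La$, put $\delta(a) = (\psi(a) - a^p)/p \in \La$. We have $\delta(I) \subset I$ and $\delta(J) \subset J$. The identities
\[
\delta(ab) = \delta(a)\psi(b) + a^p\delta(b), \qquad \delta(a+b) = \delta(a) + \delta(b) + \frac{a^p + b^p - (a+b)^p}{p}
\]
show that the ideal $J\La$ is stable under $\delta$, and hence under $\psi$.

\begin{lemma}\label{lem:Contract}
The endomorphism $\psi$ of $\La$ is finite. For every $a \in \La$, the sequence $\psi^m(a)$ converges $\fm$-adically to $\epsilon(a)$.
\end{lemma}

\begin{proof}
The ideal $\psi(\fm)\La$ is generated by $p$ and the $p$th powers of the elements of $\fm$. It has finite index, so $\psi$ is finite, by Nakayama's lemma for complete rings. For $a \in I$ we have $\psi(a) = a^p + p\delta(a) \in \fm I$. Thus $\psi^m(I) \subset \fm^m I$.
\end{proof}

\begin{lemma}\label{lem:Finite}
The ring $\La$ is finite over $A$. Moreover, for large $m$, every prime $\fa$ of $\La$ lying over $J$ satisfies $(\psi^m)^{-1}(\fa) = I$.
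\end{lemma}

\begin{proof}
Let $\fa$ be a prime of $\La$ that is minimal over $J\La$. We first show that $p \notin \fa$. If $pb \in J\La$, then
\[
\psi(b) = \delta(pb) + p^{p-1}b^p \in J\La.
\]
By induction, $p^n b \in J\La$ implies $\psi^n(b) \in J\La$. Now suppose that $p \in \fa$. By minimality, $p^n b \in J\La$ for some $n$ and some $b \notin \fa$. Then $\psi^n(b) \in \fa$. But $\psi^n(b) \equiv b^{p^n}$ modulo $p$, so $b \in \fa$, a contradiction. Hence $\fa \cap \Z_p = 0$.

By \eqref{eq:Completions}, $J$ generates the maximal ideal of $\La_I$. So there is an $s \in \La$ with $\epsilon(s) \neq 0$ and $sI \subset J\La$. The ideal $\fa$ is closed and does not contain $\epsilon(s)$. By Lemma~\ref{lem:Contract}, $\psi^m(s) \notin \fa$ for all large $m$. Since
\[
\psi^m(s)\,\psi^m(I) \subset J\La \subset \fa,
\]
we get $\psi^m(I) \subset \fa$. The prime $(\psi^m)^{-1}(\fa)$ thus contains $I$. It does not contain $p$, so it equals $I$.

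As $\psi^m$ is finite, $\La/\fa$ is finite over $\La/I = \Z_p$. This holds for each of the finitely many minimal primes of the Noetherian ring $\La/J\La$, so that ring is finite over $\Z_p$. By Nakayama's lemma for complete rings, $\La$ is finite over $A$. Finally, the primes lying over $J$ are the primes of $\La/J\La$ that do not contain $p$, and these are minimal.
\end{proof}

\begin{lemma}\label{lem:Power}
For large $m$, we have $\psi^m(\La) \subset A$.
\end{lemma}

\begin{proof}
Take $m$ as in Lemma~\ref{lem:Finite}. Since $\La$ is finite over $A$, we have
\[
\La \ot_A \widehat{A}_J = \prod_{\fa} \widehat{\La}_{\fa},
\]
where $\fa$ runs over the primes lying over $J$. For each $\fa$, the endomorphism $\psi^m$ extends to a local homomorphism $\widehat{\La}_I \to \widehat{\La}_{\fa}$. Under \eqref{eq:Completions}, this homomorphism equals the composite
\[
\widehat{A}_J \xrightarrow{\ \psi^m\ } \widehat{A}_J \to \widehat{\La}_{\fa},
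\]
because both are local and they agree on $A$.

Let $a \in \La$, and let $\hat{a}$ be its image in $\widehat{\La}_I = \widehat{A}_J$. We have shown that $\psi^m(a) \ot 1 = 1 \ot \psi^m(\hat{a})$ in $\La \ot_A \widehat{A}_J$. So the class of $\psi^m(a)$ in $(\La/A) \ot_A \widehat{A}_J$ is zero. By faithful flatness of completion, $\psi^m(a)$ lies in the localization of $A$ at $J$. It is also integral over the normal domain $A$, so it lies in $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:Torus}]
The operation $\psi$ extends to an automorphism of $\widehat{S}$. So Lemma~\ref{lem:Power} gives
\[
A_{pM} \subset \La \subset A_{L'}, \qquad L' = p^{1-m}M.
\]
The ring $A_{L'}$ is free over $A_{pM}$ on the elements $e^{\xi}$, where $\xi$ runs through representatives of $L'/pM$. Let $\omega$ be a primitive root of unity of order $p^m$. The ring $A_{L'} \ot_{\Z_p} \Z_p[\omega]$ is a domain, so the fraction fields of all three rings remain fields after tensoring with $\Q_p(\omega)$ over $\Q_p$. After this extension, $\Frac(A_{L'})$ is a Kummer extension of $\Frac(A_{pM})$, with Galois group dual to $L'/pM$. Its intermediate fields correspond to the lattices between $pM$ and $L'$. Taking invariants under $\mathrm{Gal}(\Q_p(\omega)/\Q_p)$, we obtain a lattice $L$ with
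\[
\Frac(\La) = \Frac(A_L).
\]

The ring $A_L$ is normal and finite over $A$, so it is the integral closure of $A$ in this field. Hence $\La \subset A_L$, and there is a non-zero $d \in \La$ with $d A_L \subset \La$. Let $d_0$ be the leading term of $d$. Taking leading terms in $\widehat{S}$ gives
\[
R \subset \Sym(L), \qquad d_0 \Sym(L) \subset R.
\]
Since $R$ is Noetherian, $\Sym(L)$ is finite over $R$. It is normal and has the same fraction field as $R$, so it is the normalization of $R$. By Lemma~\ref{lem:Form}(1), $\Sym(L) = \Sym(M)$. Therefore $L = M$ and $\La \subset A_M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams61} J.~F. Adams, \emph{On Chern characters and the structure of the unitary group}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 189--199.

\bibitem{AdamsW80} J.~F. Adams and C.~W. Wilkerson, \emph{Finite $H$-spaces and algebras over the Steenrod algebra}, Ann. of Math. (2) \textbf{111} (1980), 95--143.

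\bibitem{AnnalaE} T. Annala and E. Elmanto, \emph{Motivic Steenrod operations at the characteristic via infinite ramification}, arXiv:2506.05585.

\bibitem{ArtinM69} M. Artin and B. Mazur, \emph{Etale homotopy}, Lecture Notes in Math., vol.~100, Springer, 1969.

\bibitem{Atiyah61} M.~F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. IH\'ES \textbf{9} (1961), 23--64.

\bibitem{BachmannH} T. Bachmann and M.~J. Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.

\bibitem{BerthelotI70} P. Berthelot and L. Illusie, \emph{Classes de Chern en cohomologie cristalline}, C. R. Acad. Sci. Paris \textbf{270} (1970).

\bibitem{BousfieldK72} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math., vol.~304, Springer, 1972.

\bibitem{BrotoL00} C. Broto and R. Levi, \emph{Loop structures on homotopy fibers of self maps of a sphere}, Amer. J. Math. \textbf{122} (2000).

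\bibitem{DwyerMW92} W.~G. Dwyer, H.~R. Miller, and C.~W. Wilkerson, \emph{Homotopical uniqueness of classifying spaces}, Topology \textbf{31} (1992), 29--45.

\bibitem{FranklandS} M. Frankland and M. Spitzweck, \emph{Towards the dual motivic Steenrod algebra in positive characteristic}, arXiv:1711.05230.

\bibitem{HaboushL93} W. Haboush and N. Lauritzen, \emph{Varieties of unseparated flags}, Contemp. Math., vol.~153, Amer. Math. Soc., 1993, pp.~35--57.

\bibitem{Henn01} H.-W. Henn, \emph{Cohomology of groups and unstable modules over the Steenrod algebra}, in Homotopy theoretic methods in group cohomology, Birkh\"auser, 2001.

\bibitem{Ishiguro87} K. Ishiguro, \emph{Unstable Adams operations on classifying spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{102} (1987), 71--75.

\bibitem{Lannes92} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES \textbf{75} (1992), 135--244.

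\bibitem{LauritzenR97} N. Lauritzen and A.~P. Rao, \emph{Elementary counterexamples to Kodaira vanishing in prime characteristic}, Proc. Indian Acad. Sci. Math. Sci. \textbf{107} (1997), 21--25.

\bibitem{Levine14} M. Levine, \emph{A comparison of motivic and classical stable homotopy theories}, J. Topol. \textbf{7} (2014), 327--362.

\bibitem{Lurie11} J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, preprint, 2011.

\bibitem{Primozic20} E. Primozic, \emph{Motivic Steenrod operations in characteristic $p$}, Forum Math. Sigma \textbf{8} (2020), arXiv:1903.11185.

\bibitem{Spitzweck18} M. Spitzweck, \emph{A commutative $\mathbb{P}^1$-spectrum representing motivic cohomology over Dedekind domains}, M\'em. Soc. Math. Fr. \textbf{157} (2018).

\bibitem{Steenrod61} N.~E. Steenrod, \emph{The cohomology algebra of a space}, Enseign. Math. (2) \textbf{7} (1961), 153--178.

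\bibitem{Sullivan74} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. (2) \textbf{100} (1974), 1--79.

\bibitem{Voevodsky02} V. Voevodsky, \emph{Open problems in the motivic stable homotopy theory, I}, in Motives, polylogarithms and Hodge theory, Part I, Int. Press, 2002, pp.~3--34.

\bibitem{Wilkerson82} C.~W. Wilkerson, \emph{Lambda-rings, binomial domains, and vector bundles over $\mathbb{C}P(\infty)$}, Comm. Algebra \textbf{10} (1982), 311--328.

\end{thebibliography}

\end{document}
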